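\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\E}{\mathbf{E}}
\DeclareMathOperator{\Prob}{\mathbf{P}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ran}{ran}
\newcommand{\C}{\mathbf{C}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\br}[1]{\langle #1\rangle}

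\title{UNIVERSALITY BEYOND ALL ORDERS FOR NON-HERMITIAN RANDOM MATRICES}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60B20, 15B52}
\keywords{Ginibre Ensemble, Edgeworth Expansion, Decay of Correlations, Kac--Rice Formula}

\begin{document}

\begin{abstract}
We compute the eigenvalue correlation functions of an $n\times n$ matrix with complex i.i.d.\ sub-Gaussian entries up to an error $\exp(-n^c)$. They are given by an explicit Edgeworth series around the Ginibre ensemble. The series is valid in the bulk and at the edge, on all scales down to $\exp(-n^c)$, and also for discrete entries. We deduce that the truncated two-point function in the bulk is a smooth background, asymptotic to $\kappa_4/\pi^2$, plus a term decaying like $\exp(-n|z-w|^2)$. This answers a question of Cipolloni, Erd\H{o}s and Schr\"oder for these matrices. We also find the optimal rate and the first correction in bulk universality. The key new input is that an eigenvalue statistic, once averaged over one row, is essentially \emph{band-limited} in each entry of that row. The proof combines this fact with Ward identities and with the Casimir operator of $\mathrm{GL}_n$.
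\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be an $n\times n$ matrix with centred i.i.d.\ complex entries of variance $1/n$, and let $\sigma_1,\dots,\sigma_n$ be its eigenvalues. Their \emph{correlation functions} are the measures $\rho_p$ on $\C^p$ defined by
\begin{equation}\label{corr}
\int f\dif\rho_p=\E\sum_{i_1,\dots,i_p\text{ distinct}}f(\sigma_{i_1},\dots,\sigma_{i_p}).
\end{equation}
For Gaussian entries Ginibre \cite{Gin} found all $\rho_p$ explicitly. In the bulk of the unit disk, up to an exponentially small error,
\begin{equation}\label{gin}
\rho_1(z)=\frac n\pi,\qquad \rho_2(z,w)-\rho_1(z)\rho_1(w)=-\frac{n^2}{\pi^2}e^{-n|z-w|^2}.
\end{equation}

In this paper we determine every $\rho_p$ for a general sub-Gaussian entry distribution, in the entire plane, with an error $\exp(-n^c)$. The answer is the correlation function of the Ginibre ensemble weighted by an explicit polynomial. In particular, the general form of \eqref{gin} is
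\begin{equation}\label{decayintro}
\rho_2(z,w)-\rho_1(z)\rho_1(w)=\frac{\kappa_4}{\pi^2}+a_n(z,w)-\frac{n^2}{\pi^2}\Big(1+\cO\big(n^{-1}+|z-w|^2\big)\Big)e^{-n|z-w|^2},
\end{equation}
up to $\exp(-n^c)$ in a norm defined below. Here $\kappa_4$ is the fourth cumulant of the normalised entries, and $a_n$ tends to zero together with all its derivatives. For $\kappa_4\neq0$ the correlations therefore do not decay to zero. They decay to a smooth background, at exactly the Ginibre rate.

On the microscopic scale $n^{-1/2}$, universality of the leading term of $\rho_p$ was proved by Tao and Vu \cite{TV} under four moment matching. This condition was removed at the edge by Cipolloni, Erd\H{o}s and Schr\"oder \cite{CESedge}, and in the bulk by Maltsev and Osman \cite{MO}. On larger scales the correlations have been studied through linear statistics. Rider and Vir\'ag \cite{RiV} proved the central limit theorem for the Ginibre ensemble. For general entries it was obtained on the macroscopic scale in \cite{CESclt} and on all mesoscopic scales in \cite{CESmeso}. Recently Cipolloni, Erd\H{o}s and Kolupaiev proved hyperuniformity \cite{CEK1} and the perimeter law for the number variance \cite{CEK2}.

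The errors in these results for general entries are at best a fixed power of $n$, so they cannot detect the Gaussian decay in \eqref{gin} at mesoscopic distances. For example, the key covariance bound in \cite{CEK2} decays like $(n|z-w|^2)^{-1}$ until it reaches a level slightly below $n^{-1/2}$. The extension of the exponential decay in \eqref{gin} to i.i.d.\ matrices is posed as an open problem in \cite[Section 1]{CESmeso}, along with a question on eigenvector overlaps that we do not address.

The cited proofs for general entries use Girko's formula and local laws for the Hermitisation of $X-z$. We work instead with the invariant subspaces of $X$, and we need neither local laws nor Dyson Brownian motion. We expand \eqref{corr} in the cumulants of the entries up to order $n^c$. There are three obstacles.
\begin{description}[style=standard]
\item[Lack of smoothness] Eigenvalue statistics are not smooth functions of the entries. By the Kac--Rice formula, however, their average over one row is a superposition of plane waves whose frequencies lie in invariant subspaces. These subspaces are delocalised and have no arithmetic structure. Hence every derivative in an entry gains almost $n^{-1/2}$, even for a merely bounded test function.
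\item[Third cumulants] This gain leaves the third order terms of size $n^{1/2}$. The Ward identities for unitary conjugation improve them by almost $n^{-1}$.
\item[Fourth cumulants] The fourth order terms are a priori of order one, and symmetry does not remove them. We convert them into the Euler and Casimir operators of $\mathrm{GL}_n$. On a statistic of $p$ eigenvalues these act, through commutators, only on a $p\times p$ block, which gives a further small factor.
\end{description}

Several tools are taken from earlier work. The partial Schur decomposition was used to compute correlation functions in \cite{EKS}, and it is central in \cite{MO}. Cumulant expansions for random matrices go back to \cite{KKP}. Section~\ref{sec:cas} is an elementary case of Harish-Chandra's descent \cite{HC}. The net argument in Section~\ref{sec:good} adapts the method of Rudelson and Vershynin \cite{RuV08}. For single eigenvectors, delocalisation and absence of arithmetic structure were proved in \cite{RuV15} and \cite{LO}. Our polynomial weight is known in statistics as the low-degree likelihood ratio \cite{KWB}.

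\subsection*{Notations and conventions}
We set $\DD_\tau:=\{|z|\le1-\tau\}$ for a fixed $\tau\in(0,1)$. The letter $G$ denotes a complex Ginibre matrix with entries of variance $1/n$, independent of the matrix to which it is added. For a matrix $W$, $W_b$ is its $b$-th row, $W_B$ is the submatrix of rows in $B$, and $\|W\|$, $\|W\|_2$ are the operator and Hilbert--Schmidt norms. The integer $p$ is fixed and $n$ is large. Constants $C,c'$, and those implicit in $\lesssim$ and $\cO$, may change from line to line.

\section{Main results}

The entries of $X$ are independent copies of $n^{-1/2}\chi$.

\begin{assumption}\label{ass}
We have $\E\chi=\E\chi^2=0$, $\E|\chi|^2=1$ and $\E\exp(|\chi|^2/C_\chi)\le2$ for a constant $C_\chi$.
\end{assumption}

For $J\ge1$ let $\cH_J$ be the unique polynomial of degree less than $J$ in the entries and their conjugates such that
\begin{equation}\label{HJ}
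\E\big[Q(G)\cH_J(G)\big]=\E Q(X)\qquad\text{for all polynomials $Q$ of degree less than $J$}.
\end{equation}
It is the truncated Hermite series of the law of $X$. We define $\rho_p^{[J]}$ by
\[
\int f\dif\rho_p^{[J]}=\E\Big[\cH_J(G)\sum_{i_1,\dots,i_p\text{ distinct}}f\big(\sigma_{i_1}(G),\dots,\sigma_{i_p}(G)\big)\Big].
\]
Thus $\rho_p^{[1]}$ is the Ginibre correlation function. If $\chi$ is discrete then $\rho_p$ is atomic, so some limit on the resolution is necessary. For a measure $\nu$ on $\C^p$ and an exponent $c>0$ we put
\[
\|\nu\|_*:=\sup\Big\{\Big|\int f\dif\nu\Big|:\ \|f\|_\infty\le1,\ \|f\|_{C^{2p}}\le\exp(n^c)\Big\}.
\]

\begin{theorem}[Edgeworth expansion]\label{thm:main}
For every $p$ there is $c=c(p)>0$ such that, under Assumption~\ref{ass} and for $n\ge n_0(p,\chi)$,
\begin{equation}\label{main}
\big\|\rho_p-\rho_p^{[J]}\big\|_*\le n^{p+1-J/500}\qquad\text{for all }1\le J\le n^c .
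\end{equation}
In particular, the error is at most $\exp(-n^c)$ for $J=\lfloor n^c\rfloor$. If $\chi$ has an independent complex Gaussian component of variance at least $\exp(-n^c)$, then \eqref{main} holds in total variation norm. In this case $\chi$ may depend on $n$, and $n_0$ depends only on $p$ and $C_\chi$.
\end{theorem}

The next two results follow by evaluating $\rho_p^{[J]}$. In both, $\chi$ is a fixed variable satisfying Assumption~\ref{ass}, and $\kappa_4:=\E|\chi|^4-2$.

\begin{theorem}[Decay of correlations]\label{thm:decay}
There is $c>0$ such that on $\DD_\tau^2$
\[
\rho_2-\rho_1\otimes\rho_1=\Big[\frac{\kappa_4}{\pi^2}+a_n(z,w)-\frac{n^2}{\pi^2}\big(1+b_n(z,w)\big)e^{-n|z-w|^2}\Big]\dif^2z\dif^2w+\nu_n .
\]
Here $\|a_n\|_{C^k(\DD_\tau^2)}\to0$ for every $k$, $|b_n(z,w)|\lesssim n^{-1}+|z-w|^2$, and $\nu_n$ is a measure on $\C^2$ with $\|\nu_n\|_*\le\exp(-n^c)$.
\end{theorem}

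Let $\mathsf K_\varrho(z,w):=\varrho\exp\big(\pi\varrho(z\bar w-\frac12|z|^2-\frac12|w|^2)\big)$ be the kernel of the infinite Ginibre process of intensity $\varrho$.

\begin{theorem}[Rates in local universality]\label{thm:rate}
Let $f$ be supported in a fixed ball of $\C^p$, with $\|f\|_\infty\le1$ and $\|f\|_{C^{2p}}\le\exp(n^c/2)$. Put $f_{z_0}(z_1,\dots,z_p):=f(\sqrt n(z_1-z_0),\dots,\sqrt n(z_p-z_0))$.
\begin{enumerate}[label=(\roman*)]
\item Uniformly in $|z_0|\le2$, hence also at the edge, $\int f_{z_0}\dif\rho_p=\int f_{z_0}\dif\rho_p^{[1]}+\cO(n^{-1/2})$.
\item There is a function $\varrho_n(z)=\frac n\pi-\frac{\kappa_4}\pi(2|z|^2-1)+o(1)$ such that, uniformly in $z_0\in\DD_\tau$,
\[
\int f_{z_0}\dif\rho_p=\int f_{z_0}\det\big[\mathsf K_{\varrho_n(z_0)}(z_i,z_j)\big]_{i,j=1}^p\prod_i\dif^2z_i+\cO(n^{-3/2}).
\]
\end{enumerate}
\end{theorem}

\begin{remark}~
\begin{enumerate}[label=(\roman*)]
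\item The rate in bulk universality is thus $1/n$. It cannot be improved if $\kappa_4(2|z_0|^2-1)\ne0$, and the whole correction at this order is a change of intensity.
\item The $p$-th moment of a linear statistic is a sum of integrals against $\rho_1,\dots,\rho_p$. So Theorem~\ref{thm:main} computes the moments of smooth mesoscopic statistics, as studied in \cite{CESmeso}, with a stretched exponential error.
\item We have not optimised $c$ or the constant $500$. We do not treat real matrices, heavier tails, or growing $p$. Section~\ref{sec:cas} uses the complex structure in an essential way.
\end{enumerate}
\end{remark}

\section{Proof strategy}

Set $\epsilon:=10^{-4}$. Proposition~\ref{pro:good} below provides an exponent $c_1=c_1(p)>0$. We then choose $\omega=\omega(p)>0$ much smaller than $c_1$ and $\epsilon$, and put
\[
\ell:=n^\omega,\qquad c:=\omega/10,\qquad K:=10J+100,
\]
where $J\le n^c$ is fixed from now on. Combinatorial factors $(C\ell)^{Ck}$ are then at most $n^{\epsilon k}$. We call a quantity \emph{negligible} if it is $\cO(e^{-\ell^3})$.

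By Appendix~\ref{app:remove} it suffices to prove the total variation bound when $\chi$ has a Gaussian component of variance $\delta^2\ge e^{-2\ell}$. We assume this until the appendices. Consider the Ornstein--Uhlenbeck interpolation $X_t:=e^{-t/2}X+\sqrt{1-e^{-t}}\,G$. For a fixed $t$ we split off half of its Gaussian component and write, in distribution,
\[
X_t=X'+sG,\qquad s^2:=\tfrac12\big(1-e^{-t}(1-\delta^2)\big),\qquad x:=\sqrt nX_t,\qquad x':=\sqrt nX'.
\]
The entries of $x'$ have variance at least $\frac12$ and still contain a Gaussian component of variance $s^2$. Let $\kappa_{ij}(t)$ be the joint cumulant of $i$ copies of $x_{11}$ and $j$ copies of $\bar x_{11}$. For $k=i+j\ge3$ we have $\kappa_{ij}(t)=e^{-kt/2}\kappa_{ij}(0)$ and $|\kappa_{ij}(t)|\le(Ck)^{2k}$.

An \emph{invariant pair} of a matrix $Y$ is an $n\times p$ isometry $W$ together with a $p\times p$ matrix $T$ such that $YW=WT$. For a bounded measurable $f$ on $\C^{p\times p}$, invariant under unitary conjugation, define
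\[
F_f(Y):=\sum_{(W,T)}f(T).
\]
The sum contains one pair for each $p$-dimensional invariant subspace, so it has $\binom np$ terms for almost every $Y$. The sum in \eqref{corr} is of this form. We measure the arithmetic structure of $\theta\in\C^n$ by
\[
\psi(\theta):=\sum_b\Big(1-\big|\E e^{\ii\Re(\theta_bx'_{11})}\big|^2\Big).
\]

\begin{proposition}[Invariant subspaces]\label{pro:good}
There are $C_0,c_0>0$ and $c_1=c_1(p)>0$ such that, for each $t\ge0$, with probability at least $1-\exp(-n^{c_1})$ every invariant pair of $X_t$ is \emph{good}. This means that $\|T\|\le C_0$, that $\max_b\|W_b\|\le n^{-1/2+\epsilon}$, and that
\begin{equation}\label{nores}
\psi(\theta)\ge c_0\min\big(|\theta|^2,n^{1/4}\big)\qquad\text{for all $\theta\in\ran W$ with }|\theta|\le\exp(n^{1/5}).
\end{equation}
\end{proposition}

We take $C_0$ so large that $\|X_t\|,\|G\|\le C_0$ with probability at least $1-e^{-n}$.

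Next we introduce notation for derivatives. The matrix $x$ has a Schwartz density, so $\E\Phi(X_t)$ makes sense for every tempered distribution $\Phi$. We call $\Phi$ \emph{invariant} if it is invariant under unitary conjugation. For a polynomial $P$ in formal variables $\xi_{ab},\bar\xi_{ab}$, let $P(\partial)$ be obtained by substituting the Wirtinger derivatives $\partial_{ab},\bar\partial_{ab}$ in $x_{ab}$. We put
\[
\br P_\Phi:=\E\big[P(\partial)\Phi(X_t)\big],\qquad w_\Phi(\Gamma):=n^{(1/2-3\epsilon)|\Gamma|}\,|\br\Gamma_\Phi|,
\]
where $\Gamma$ is a monomial and $|\Gamma|$ is its degree. A cumulant expansion replaces multiplication by an entry with a differential operator. The corresponding symbols are
\[
[x_{ab}]:=\bar\xi_{ab}+S_{ab},\qquad[\bar x_{ab}]:=\xi_{ab}+\bar S_{ab},\qquad S_{ab}:=\sum_{2\le i+j<K}\frac{\kappa_{i+1,j}(t)}{i!\,j!}\xi_{ab}^i\bar\xi_{ab}^j,
\]
and $[x_\alpha x_\beta]:=[x_\alpha][x_\beta]+\delta_{\alpha\beta}\,\partial S_\alpha/\partial\xi_\alpha$ for index pairs $\alpha,\beta$. An invariant $\Phi$ is called \emph{$M$-regular} if, for all monomials with $|\Gamma|\le\ell/2$ and all $\mathsf m\in\{x_\alpha,\bar x_\alpha,x_\alpha x_\beta\}$,
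\begin{align}
w_\Phi(\Gamma)&\le M,\label{rega}\\
\big|\E[\mathsf m\,\Gamma(\partial)\Phi(X_t)]-\br{[\mathsf m]\Gamma}_\Phi\big|&\le Mn^{-(1/2-3\epsilon)|\Gamma|-K/3}.\label{regb}
\end{align}

From now on $F:=F_f$, where $|f|\le p!$ and $f(T)=0$ for $\|T\|>C_0$.

\begin{proposition}[A priori smoothness]\label{pro:smooth}
For every $t\ge0$ the function $F$ is $Cn^p$-regular.
\end{proposition}

The factor $n^p$ is the trivial bound on $F$. It does no harm because it does not grow with the number of derivatives. The last input concerns the holomorphic Euler and Casimir operators
\[
\cE:=\sum_{a,b}x_{ab}\partial_{ab},\qquad\cC:=\sum_{a,b,c,d}x_{bc}x_{ad}\partial_{ac}\partial_{bd}.
\]
Both commute with conjugations and dilations. Proposition~\ref{pro:smooth} suggests that they have sizes $n$ and $n^2$. On $F$ they are smaller.

\begin{proposition}[Gain from invariant operators]\label{pro:gain}
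Let $t\ge n^{-1/4}$. There is an invariant function $F^\flat$ such that $\br\Gamma_F-\br\Gamma_{F^\flat}$ is negligible for $|\Gamma|\le\ell$. Moreover, for $0\le j\le\ell$ and any $\cD_1,\dots,\cD_j\in\{n^{-1}\cE,n^{-2}\cC\}$, the distribution $\cD_1\cdots\cD_jF^\flat$ is $M_j$-regular with $M_j:=Cn^{p-j/6}$.
\end{proposition}

In Section~\ref{sec:main} we deduce Theorem~\ref{thm:main} from the last two propositions. They are proved in Sections~\ref{sec:smooth} and~\ref{sec:cas}, and Proposition~\ref{pro:good} is proved in Section~\ref{sec:good}. Appendix~\ref{app:gin} contains the Gaussian computations for Theorems~\ref{thm:decay} and~\ref{thm:rate}.

\section{Edgeworth expansion: Proof of Theorem~\ref{thm:main}}\label{sec:main}

We view a monomial $\Gamma$ as a multigraph on the indices occurring in it, with an edge from $a$ to $b$ for each factor $\xi_{ab}$ or $\bar\xi_{ab}$. For invariant $\Phi$ the value $\br\Gamma_\Phi$ is unchanged by relabelling the vertices. A factor $\xi_{ab}$ contributes $+1$ to the \emph{charge} of $a$ and $-1$ to that of $b$, and $\bar\xi_{ab}$ contributes the opposite. A vertex is \emph{charged} if its total charge is nonzero. In particular, vertices of odd degree are charged. A \emph{quartic component} is a connected component $\xi_{ab}^2\bar\xi_{ab}^2$ with $a\ne b$. The following three lemmas are proved after the theorem.

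\begin{lemma}\label{lem:charge}
If $\Gamma$ has at least $q$ charged vertices, $q\le K/10$ and $|\Gamma|+qK\le\ell/2$, then $w_F(\Gamma)\lesssim n^{p-0.45q}$.
\end{lemma}

\begin{lemma}\label{lem:quartic}
Let $t\ge n^{-1/4}$. If $\Gamma$ has at least $r$ quartic components, $r\le K/10$ and $|\Gamma|+3rK\le\ell/2$, then $w_F(\Gamma)\lesssim n^{p-r/20}$.
\end{lemma}

\begin{lemma}\label{lem:count}
Let $P$ be a product of $m\le J/3+1$ factors of the form $\sum_{a,b}\xi_{ab}^i\bar\xi_{ab}^j$ with $i+j\ge3$, and let its degree be $d\le J+K$. Then for all $t\ge0$
\[
\min(1,Kt)^{m-1}|\br P_F|\lesssim n^{p+1/5-d/300}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $(\cdot)_{<J}$ and $(\cdot)_{\ge J}$ denote the parts of degree $<J$ and $\ge J$ of a power series. Define
\[
\Xi_t:=\sum_{a,b}\sum_{3\le i+j\le K}\frac{\kappa_{ij}(t)}{i!\,j!}\xi_{ab}^i\bar\xi_{ab}^j,\qquad Z_t:=\big(e^{\Xi_0-\Xi_t}\big)_{<J}.
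\]
Then $Z_0=1$ and $\dot Z_t=-(\dot\Xi_tZ_t)_{<J}$. The flow has generator $\sum_{a,b}(\partial_{ab}\bar\partial_{ab}-\frac12x_{ab}\partial_{ab}-\frac12\bar x_{ab}\bar\partial_{ab})$. Replacing the entries in it by their symbols gives $\dot\Xi_t$. The moduli of the coefficients of $Z_t$ sum to at most $n^J$. Therefore \eqref{regb} gives
\[
\frac{\mathrm d}{\mathrm dt}\br{Z_t}_F=\big\langle(\dot\Xi_tZ_t)_{\ge J}\big\rangle_F+\cO(n^{p+2+J-K/3}).
\]
The part of degree $d$ of $\dot\Xi_tZ_t$ is a combination of products as in Lemma~\ref{lem:count}. In a product of $m$ factors, $m-1$ come from $\Xi_0-\Xi_t$, and $|\kappa_{ij}(0)-\kappa_{ij}(t)|\le\min(1,Kt)|\kappa_{ij}(0)|$. Apart from the powers of $\min(1,Kt)$, the coefficients have total size at most $n^{\epsilon d}$. We sum over $d\ge J$ and integrate up to $t_*:=\ell^4$ to get
\begin{equation}\label{integrated}
\big|\E F(X)-\br{Z_{t_*}}_F\big|\lesssim n^{p+1/2-J/500}.
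\end{equation}

At time $t_*$ we may replace $\Xi_{t_*}$ by $0$ and $X_{t_*}$ by $G$. Indeed, after the derivatives are moved onto the Gaussian density, the error is at most $e^{-t_*/2}n^{CJ}$. We are left with $\E[(e^{\Xi_0})_{<J}(\partial)F(G)]$. By Gaussian integration by parts this is the expectation of $F(G)$ times a polynomial of degree less than $J$. By the definition of cumulants that polynomial satisfies \eqref{HJ}, so it is $\cH_J$.

Finally, $\|\cH_J(G)\|_{L^2}\le n^{CJ}$, so the restriction of $f$ to $\|T\|\le C_0$ changes both expectations negligibly. Thus \eqref{integrated} gives the total variation bound, with a factor $n^{1/2}$ to spare.
\end{proof}

For the lemmas we need the Ward identities. An invariant $\Phi$ is annihilated by the complexified generators of unitary conjugation,
\[
\sum_i\big(x_{bi}\partial_{ai}-x_{ia}\partial_{ib}-\bar x_{ai}\bar\partial_{bi}+\bar x_{ib}\bar\partial_{ia}\big)\Phi=0.
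\]
Apply $\Gamma(\partial)$ and take expectations. The terms in which a derivative hits a coefficient give $\br{\cL_{ab}\Gamma}_\Phi$, where
\[
\cL_{ab}:=\sum_i\Big(\xi_{ai}\frac{\partial}{\partial\xi_{bi}}-\xi_{ib}\frac{\partial}{\partial\xi_{ia}}-\bar\xi_{bi}\frac{\partial}{\partial\bar\xi_{ai}}+\bar\xi_{ia}\frac{\partial}{\partial\bar\xi_{ib}}\Big).
\]
In the other terms we use \eqref{regb}. The linear parts of the symbols cancel. So for $M$-regular $\Phi$,
\begin{equation}\label{ward}
\br{\cL_{ab}\Gamma}_\Phi=-\sum_i\big\langle\big(S_{bi}\xi_{ai}-S_{ia}\xi_{ib}-\bar S_{ai}\bar\xi_{bi}+\bar S_{ib}\bar\xi_{ia}\big)\Gamma\big\rangle_\Phi+\cO\big(Mn^{1-(1/2-3\epsilon)|\Gamma|-K/3}\big).
\end{equation}
Every graph on the right arises by adding $k\in[3,K]$ edges between $\{a,b\}$ and $i$. For given $i$ and $k$ the coefficients have total size at most $n^{\epsilon k}$.

\begin{proof}[Proof of Lemma~\ref{lem:charge}]
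Let $M=Cn^p$ be as in Proposition~\ref{pro:smooth}. We show $w_F(\Gamma)\le Mn^{-0.45q}$ by induction on $q$. For $q\le0$ this is \eqref{rega}. If $a$ is charged, then $\cL_{aa}\Gamma$ is a nonzero integer multiple of $\Gamma$. Consider \eqref{ward} with $b=a$. At least $q-1$ charged vertices survive if $i$ is a new vertex, and at least $q-2$ survive for the at most $\ell$ other values of $i$. Hence
\[
w_F(\Gamma)\lesssim M\big(n^{-1/2+12\epsilon-0.45(q-1)}+\ell n^{-3/2+12\epsilon-0.45(q-2)}+n^{1-K/3}\big).
\]
The right side is at most $Mn^{-0.45q-0.01}$, which closes the induction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:quartic}]
We show by induction on $r$ that $w_\Phi(\Gamma)\le M_jn^{-r/20}$ for all $\Phi=\cD_1\cdots\cD_jF^\flat$ with $j+r\le K/10$. For $r\le0$ this is Proposition~\ref{pro:gain}, and the case $j=0$ implies the lemma.

Write $\Gamma=\Gamma'\xi_{ac}^2\bar\xi_{ac}^2$ with a quartic component split off, and let $b,d$ be new vertices. We call a quantity an \emph{error} if, after multiplication by $n^{(1/2-3\epsilon)|\Gamma|}$, it is $\cO(M_jn^{-r/20-1/12})$. The remainders in \eqref{regb} and \eqref{ward} are errors below. Moreover, every graph that appears below keeps at least $r-5$ quartic components and has at most $|\Gamma|+3K$ edges. By induction its weight $w_\Phi$ is at most $M_jn^{-r/20+1/4}$. A sum of such graphs is therefore an error if its total prefactor, in terms of $w_\Phi$, is $\cO(n^{-1/3})$.

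A direct computation gives
\[
\xi_{ac}^2\bar\xi_{ac}^2=2\xi_{ac}\bar\xi_{ac}\xi_{bd}\bar\xi_{bd}+2\xi_{ad}\xi_{bc}\bar\xi_{ac}\bar\xi_{bd}-\cL_{ba}\big(\xi_{ac}^2\bar\xi_{ac}\bar\xi_{bc}\big)+2\cL_{cd}\big(\xi_{ac}\xi_{bc}\bar\xi_{ac}\bar\xi_{bd}\big).
\]
Multiply by $\Gamma'$, which is annihilated by $\cL_{ba}$ and $\cL_{cd}$. By \eqref{ward} the last two terms have prefactor $\cO(n^{-1/2+12\epsilon})$, so they are errors. For the first two terms we claim that, up to errors,
\begin{equation}\label{toEC}
\br{\Gamma'\xi_{ac}\bar\xi_{ac}\xi_{bd}\bar\xi_{bd}}_\Phi=n^{-2}\br{\Gamma'\xi_{ac}\bar\xi_{ac}}_{\cE\Phi},\qquad
\br{\Gamma'\xi_{ad}\xi_{bc}\bar\xi_{ac}\bar\xi_{bd}}_\Phi=n^{-4}\br{\Gamma'}_{\cC\Phi}.
\end{equation}

Expand the right sides by the Leibniz rule and \eqref{regb}. Consider the terms in which all summation indices are distinct and new, and every entry $x_\alpha$ is replaced by $\bar\xi_\alpha$. They give the left sides times $1+\cO(\ell/n)$. The other terms have the following prefactors.
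\begin{itemize}
\item Terms with a factor $S$ have at least one more edge. The prefactor is $\cO(n^{-1/2+20\epsilon})$.
\item If a summation index is not new, or two of them coincide, the prefactor is $\cO(\ell/n)$.
\item Each derivative that hits a coefficient of $\cE$ or $\cC$ fixes two summation indices, in at most $\ell$ ways, and removes two edges. The prefactor is $\cO(\ell/n)$.
\item The term $\delta_{\alpha\beta}\,\partial S_\alpha/\partial\xi_\alpha$ loses two summations and at most one edge. The prefactor is $\cO(n^{-1})$.
\end{itemize}
Each term touches at most four components of $\Gamma'$. This proves \eqref{toEC}.

We apply the induction hypothesis with $r-1$ and $j+1$ to the right sides of \eqref{toEC}. This gives
\[
w_\Phi(\Gamma)\lesssim M_{j+1}n^{-(r-1)/20}+M_jn^{-r/20-1/12}\lesssim M_jn^{-r/20-1/12},
\]
which closes the induction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
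Expand $P$ according to which indices coincide. There are at most $n^{\epsilon d}$ patterns. Each gives a graph $\Gamma$ with $d$ edges in which every occupied entry has multiplicity at least three. Suppose that $\Gamma$ has $v$ vertices, $q\le2m$ charged vertices and $r\le m$ quartic components. It occurs with at most $n^v$ labellings, and
\[
\min(1,Kt)^{m-1}w_F(\Gamma)\lesssim n^{p+1/5-0.3q-r/60}.
\]
For $t\ge n^{-1/4}$ this is the geometric mean of the two previous lemmas with weights $\frac23$ and $\frac13$. For smaller $t$ it follows from Lemma~\ref{lem:charge} and $Kt\le n^{-1/5}$. Since $\frac1{240}-4\epsilon>\frac1{300}$, it remains to show that
\begin{equation}\label{exponent}
v-\frac d2-0.3q-\frac r{60}=\sum_a\Big(1-\frac{\deg a}4-0.3\cdot\mathbf 1(a\text{ charged})\Big)-\frac r{60}\le-\frac d{240}.
\end{equation}

A vertex of degree $3$ is charged and contributes $-\deg a/60$. A vertex of degree at least $5$ contributes at most $-\deg a/20$. A vertex of degree $4$ contributes at most $0$, and it is joined to a single neighbour by four parallel edges. The vertices of degree $4$ whose neighbour has larger degree have total degree at most that of the vertices of degree at least $5$. The remaining ones form components of total degree $8$. Each of these is quartic or has two charged vertices, so it contributes at most $-1/60$. Hence the left side of \eqref{exponent} is at most $-\frac1{480}\sum_a\deg a=-d/240$.
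\end{proof}

\section{Smoothness in a single entry: Proof of Proposition~\ref{pro:smooth}}\label{sec:smooth}

Proposition~\ref{pro:smooth} is the case $j=0$ of the following lemma, which we use again in Section~\ref{sec:cas}.

\begin{lemma}\label{lem:crit}
Let $0\le j\le\ell$. Let $\Phi$ be an invariant distribution such that for every deterministic $X'$
\[
\E_G\Phi(X'+sG)=\E_G\sum_{(W,T)}h(W,T,G),\qquad|h|\le M(1+\|G\|)^j(1+\|T\|)^{2j}.
\]
Here the sum runs over the invariant subspaces of $X'+sG$, and $h$ does not depend on the choice of basis in $\ran W$. Then $\Phi$ is $C^{j+1}n^pM$-regular.
\end{lemma}

\begin{proof}
Let $M=1$. Split $\E_G\Phi(X'+sG)=\Phi_{\rm g}(x')+\Phi_{\rm b}(x')$ into the contributions of good and bad pairs. By Proposition~\ref{pro:good} and H\"older's inequality, $\|\Phi_{\rm b}(x')\|_{L^2}\le C^\ell n^p\exp(-n^{c_1}/4)$. Inside an expectation, up to $\ell$ derivatives can be moved onto the Gaussian component of $x'$ at a cost $(C\ell/s)^\ell\le e^{C\ell^2}$. So $\Phi_{\rm b}$ contributes negligibly to \eqref{rega} and \eqref{regb}.

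To study $\Phi_{\rm g}$ we fix $G$, set $h=0$ on bad pairs, and normalise so that $|h|\le1$. The normalising factor contributes $C^{j+1}$ when we finally average over $G$. For a set $I$ of at most $\ell+2$ entries and $y\in\C^I$ put
\[
\Psi(y):=\E\Big[\sum_{(W,T)}h\ \Big|\ x'_\alpha=y_\alpha,\ \alpha\in I\Big],\qquad|\Psi|\le n^p.
\]
Let $\lambda:=n^{-1/2+2\epsilon}$. Let $\Delta_k^\alpha$, $k\ge0$, be smooth Littlewood--Paley projections in $y_\alpha$, onto frequencies at most $2\lambda$ for $k=0$, and in $[2^{k-1}\lambda,2^{k+1}\lambda]$ for $k\ge1$. The main estimate is that for almost every $y$
\begin{equation}\label{band}
|\Delta_k^\alpha\Psi(y)|\le2^{-3\ell k}e^{-n^\epsilon}(1+|y|+\|G\|)^{2p},\qquad k\ge1,\ \alpha\in I .
\end{equation}

\emph{Step 1: The Kac--Rice formula.} Let $\alpha=(a,b)$. Denote row $a$ of $x$ by $\mathbf r$ and fix all other rows. Column $a$ of the adjugate of $X_t-z$ is a polynomial vector $v(z)$ that does not depend on $\mathbf r$, and
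\[
\det(X_t-z)=n^{-1/2}\,\mathbf r\,v(z)-zv_a(z).
\]
Rank deficiency of an $(n-1)\times n$ matrix has complex codimension two. Hence for almost all choices of the other rows $v$ has no zero, and $v(z)$ is an eigenvector whenever $z$ is an eigenvalue.

Let $\mathbf z\in\C^p$ be such that $v(z_1),\dots,v(z_p)$ are linearly independent. Let $W=W(\mathbf z)$ be an orthonormal basis of their span, and let $T=T(\mathbf z)$ represent the map $v(z_i)\mapsto z_iv(z_i)$ in this basis. Then $z_1,\dots,z_p$ are eigenvalues exactly when $\mathbf rW=u$, where $u:=\sqrt nW_aT$. In that case $(W,T)$ is the corresponding invariant pair. The Kac--Rice (coarea) formula gives
\begin{equation}\label{KR}
\E_{\mathbf r}\sum_{(W,T)}h=\int_{\C^p}h(W(\mathbf z),T(\mathbf z),G)\,\E_{\mathbf r}\big[\delta(\mathbf rW-u)\,Q_{\mathbf z}(\mathbf r)\big]\dif\mathbf z .
\end{equation}
Here $Q_{\mathbf z}$ is $\prod_i|\partial_z\det(X_t-z)|^2_{z=z_i}$ times a positive factor independent of $\mathbf r$. The formula also holds when the entries in $I$ are frozen, since a good $W$ keeps rank $p$ after $\ell+2$ of its rows are removed.

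The polynomial $Q_{\mathbf z}\ge0$ has degree at most $2p$, and only its values on $\{\mathbf rW=u\}$ matter. We compose it with the orthogonal projection onto this affine space, so that it depends only on $\mathbf r(1-WW^*)$. Now apply \eqref{KR} with $h=\mathbf 1({\rm good})$ to an auxiliary Gaussian row $\mathbf g$ whose entries have variance $n$. The vector $\mathbf gW$ is independent of $Q_{\mathbf z}(\mathbf g)$, and its density at $u$ is at least $c'n^{-p}$. The left side is at most $n^p$. Therefore $\int_{\rm good}\E Q_{\mathbf z}(\mathbf g)\dif\mathbf z\lesssim n^{2p}$.

Let $|Q|$ denote the sum of the moduli of the coefficients of $Q$. Gaussian $L^1$ and $L^2$ norms are comparable in bounded degree, so the Hermite expansion gives $|Q_{\mathbf z}|\le n^C\E Q_{\mathbf z}(\mathbf g)$. Thus, uniformly in the other rows,
\begin{equation}\label{Qbound}
\int_{\rm good}|Q_{\mathbf z}|\dif\mathbf z\le n^C .
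\end{equation}

\emph{Step 2: Proof of \eqref{band}.} Insert
\[
\delta(\mathbf rW-u)=(2\pi)^{-2p}\int_{\C^p}e^{\ii\Re[(\mathbf rW-u)\zeta]}\dif\zeta
\]
into \eqref{KR} and put $\theta:=W\zeta$. As a function of $y_\alpha$, the integrand is a polynomial times a plane wave whose frequency has modulus $|\theta_b|\le n^{-1/2+\epsilon}|\zeta|$. It is annihilated by $\Delta_k^\alpha$ unless $|\zeta|\ge2^{k-1}n^\epsilon$.

A monomial of $Q_{\mathbf z}$ involves at most $2p$ entries. Averaging over the other free entries of the row gives a product of characteristic functions. Its modulus is at most
\[
\pi(\zeta):=\min\big(e^{C\ell-\psi(\theta)/2},\,e^{-s^2|\theta|^2/8}\big).
\]
The second bound uses the Gaussian component of $x'$ and the delocalisation of $W$. We use \eqref{nores} for $|\zeta|\le\exp(n^{1/5})$, and $s\gtrsim e^{-\ell}$ for larger $\zeta$. This gives
\[
\int_{|\zeta|\ge2^{k-1}n^\epsilon}\pi(\zeta)\dif\zeta\le2^{-3\ell k}\int_{|\zeta|\ge n^\epsilon}|\zeta|^{3\ell}\pi(\zeta)\dif\zeta\le2^{-3\ell k}\exp(-c'n^{2\epsilon}).
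\]
The monomial itself, and the convolution with the kernel of $\Delta_k^\alpha$, contribute at most $n^C(1+|y|+\|G\|)^{2p}$. Together with \eqref{Qbound} this proves \eqref{band}.

\emph{Step 3: Derivatives.} Let $\Gamma$ be a monomial in the entries of $I$, with $|\Gamma|\le\ell$ and $|I|\le|\Gamma|+2$. Decompose $\Psi=\sum_{(k_\alpha)}\prod_{\alpha\in I}\Delta^\alpha_{k_\alpha}\Psi$. By Bernstein's inequality, the term with all $k_\alpha=0$ contributes at most $C^{|\Gamma|+1}n^p\lambda^{|\Gamma|}$ to $\Gamma(\partial)\Psi$. There are at most $2^{k|I|}$ terms with $\max_\alpha k_\alpha=k\ge1$. In these each derivative costs at most $C2^k$, and \eqref{band} applies to the largest index. Their sum is therefore at most $e^{-n^\epsilon/2}(1+|y|+\|G\|)^{2p}$.

We average over $G$ and over all but two of the frozen entries. For any $\alpha,\beta$ and $|\Gamma|\le\ell$ we obtain
\begin{equation}\label{cond}
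\big|\E[\Gamma(\partial)\Phi_{\rm g}\mid x'_\alpha,x'_\beta]\big|\le C^{j+1}n^{p-(1/2-3\epsilon)|\Gamma|}\big(1+|x'_\alpha|+|x'_\beta|\big)^{2p}.
\end{equation}
This gives \eqref{rega}.

\emph{Step 4: The cumulant expansion.} Gaussian integration by parts in $G$ replaces $x_\alpha$ by $x'_\alpha+s^2\bar\partial_\alpha$. Both terms in \eqref{regb} are then linear functionals of $U:=\E[\Gamma(\partial)\Phi_{\rm g}\mid x'_\alpha,x'_\beta]$. By the definition of cumulants, these functionals agree on polynomials of degree less than $K-1$. So we may subtract from $U$ its Taylor polynomial of degree $K-2$ at the origin. The remainder is controlled by the derivatives of $U$ of orders between $K-1$ and $2K$. By \eqref{cond} the difference is at most $C^{j+1}(CK)^{CK}n^{p-(1/2-3\epsilon)(|\Gamma|+K-1)}$. This gives \eqref{regb}.
\end{proof}

\section{The Casimir operator: Proof of Proposition~\ref{pro:gain}}\label{sec:cas}

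Here $s^2\gtrsim n^{-1/4}$. We put $N:=n/s^2$ and $\Omega:=n^\epsilon\sqrt N$. An invariant pair of $Y$ gives a partial Schur decomposition
\[
Y=U\begin{pmatrix}T&B\\0&Y'\end{pmatrix}U^*,
\]
where $W$ consists of the first $p$ columns of the unitary $U$. The Jacobian is $|\Theta|^2$, where $\Theta(T,Y'):=\det(T\otimes1-1\otimes Y')$. That is, with a suitably normalised Haar measure,
\begin{equation}\label{schur}
\int\sum_{(W,T)}(\cdots)\dif Y=\int(\cdots)\,|\Theta|^2\dif U\dif T\dif B\dif Y'.
\end{equation}

\emph{Step 1: Smoothing the test function.} Fix $X'$, let $Y=X'+sG$, and choose an invariant subspace uniformly. Given $U,B,Y'$, the block $T$ has density proportional to $|\Theta|^2\gamma$, where
\[
\gamma(T):=\exp\big(-N\|T-T_0\|_2^2\big),\qquad T_0:=W^*X'W .
\]
We claim that its characteristic function at $\nu\in\C^{p^2}$ has modulus at most $e^{-|\nu|^2/8N}$. Translate so that $T_0=0$ and put $\mu:=\ii\nu/4N$. Since $\Theta$ is a holomorphic polynomial, we may shift the contours by $T\to T+\mu$, $\bar T\to\bar T-\bar\mu$. This gives
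\[
\Big|\int|\Theta|^2\gamma\,e^{\ii\Re\br{\nu,T}}\dif T\Big|\le e^{-|\nu|^2/8N}\int\big(|\Theta|\gamma^{1/2}\big)(T+\mu)\,\big(|\Theta|\gamma^{1/2}\big)(T-\mu)\dif T ,
\]
and the claim follows from the Cauchy--Schwarz inequality.

Let $f^\flat$ be obtained from $f$ by a smooth radial Fourier cutoff, equal to $1$ for $|\nu|\le\Omega$ and to $0$ for $|\nu|\ge2\Omega$. Put $F^\flat:=F_{f^\flat}$. Since $\|f\|_{L^1}\lesssim1$, the claim gives
\[
\sup_{X'}\big|\E_G(F-F^\flat)(X'+sG)\big|\le\exp(-c'n^{2\epsilon}).
\]
Moving the derivatives onto the Gaussian component of $x'$ proves the first assertion. By Bernstein's inequality, the derivatives of $f^\flat$ of order $k$ are bounded by $C(2\Omega)^k$.

\emph{Step 2: Descent to the diagonal blocks.} Let $H(T,Y')$ be smooth, with derivatives of polynomial growth, and invariant under unitary conjugation of each block. Define $\Ind H:=\sum_{(W,T)}H/\Theta$. By \eqref{schur}, for a Schwartz function $\varphi$,
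\begin{equation}\label{ind}
\int\varphi\Ind H\dif Y=\int H\,\bar\Theta\,\varphi\dif U\dif T\dif B\dif Y'.
\end{equation}
We claim that for $\cD\in\{\cE,\cC\}$
\begin{equation}\label{descent}
\cD\Ind H=\Ind\big((\cD_T+\cD')H\big),\qquad(\cD_T+\cD')\Theta=0 .
\end{equation}
Here $\cD'$ is a holomorphic differential operator in $Y'$. The operator $\cE_T$ is the Euler operator in $T$, and $\cC_T$ is the Casimir operator in $T$ plus a multiple of $\cE_T$ with coefficient $\cO(n)$.

Let $E_{ab}:=\sum_iY_{bi}\,\partial/\partial Y_{ai}$. Then
\[
\cE=\sum_aE_{aa},\qquad\cC=\sum_{a,b}E_{ab}E_{ba}-n\cE,\qquad[E_{ba},E_{ab}]=E_{aa}-E_{bb}.
\]
The transposes of $\cE$ and $\cC$ are $-\cE-n^2$ and $\sum E_{ab}E_{ba}+3n\cE+2n^3$. We apply them to $\varphi$ in \eqref{ind}. They commute with conjugation, so we may compute at $U=1$.

Unless $b\le p<a$, the field $E_{ab}$ is tangent to the block triangular matrices. After integration over $B$ it acts as follows.
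\begin{itemize}
\item For $a\le p<b$ it is a translation in $B$, so it gives zero.
\item For $a,b\le p$ it acts as the corresponding field in $T$, minus $(n-p)\delta_{ab}$.
\item For $a,b>p$ it acts as the corresponding field in $Y'$.
\end{itemize}
In the products $E_{ba}E_{ab}$ with $a\le p<b$ we first commute $E_{ab}$ to the left. Then we transpose back in $T$ and $Y'$. Holomorphic derivatives do not act on $\bar\Theta$, so this proves the first identity in \eqref{descent}.

For the second, fix a block triangular matrix with simple spectrum. Let $H$ be $\Theta$ times a cutoff in the characteristic polynomial of $T$ that selects its upper left block. Near this matrix $\Ind H=1$, so $\cD\Ind H=0$. Hence $(\cD_T+\cD')\Theta$ vanishes there. Such matrices are dense, which proves \eqref{descent}.

\emph{Step 3: The gain.} If $A$ is a differential operator in $T$ alone, then \eqref{descent} gives $(\cD_T+\cD')A\Theta=[\cD_T,A]\Theta$. Since $F^\flat=\Ind(f^\flat\Theta)$, we obtain
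\[
\cD_1\cdots\cD_jF^\flat=\Ind(A\Theta),\qquad A:=[\cD_{1,T},[\cdots[\cD_{j,T},f^\flat]\cdots]] .
\]
The operator $A$ is a combination of terms $T^\kappa(\partial^\alpha f^\flat)\partial^\beta$ with multi-indices satisfying $|\kappa|\le2j$ and $|\beta|\le j$. Give such a term the weight $\Omega^{|\alpha|}(n/s)^{|\beta|}$ times the modulus of its coefficient. Note that $j\le\Omega\le n/s$.

The top order terms cancel in each commutator. So a commutator with $\cE_T$ does not raise $|\beta|$, and it multiplies the total weight by at most $C\Omega$. A commutator with $\cC_T$ raises $|\beta|$ by at most one, and it multiplies the total weight by at most $C\Omega n/s$. Both $\Omega/n$ and $\Omega/(ns)$ are $\cO(n^{-1/4+\epsilon})$. Hence $A$ has total weight at most $(Cn^{-1/4+\epsilon})^j$.

Now let $\varphi$ in \eqref{ind} be the density of $X'+sG$, and integrate by parts in $T$. Again $\bar\Theta$ is unaffected. With $A^{\rm t}$ the transpose of $A$, we get
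\[
\E_G(\cD_1\cdots\cD_jF^\flat)(X'+sG)=\E_G\sum_{(W,T)}h,\qquad h:=\gamma^{-1}A^{\rm t}\gamma .
\]
The function $h$ depends only on $T$ and on $T-T_0=sW^*GW$. A holomorphic derivative falling on $\gamma$ costs at most $N\|T-T_0\|\le\|G\|n/s$, and one falling on a coefficient costs at most $C\Omega$. Therefore $|h|\le Cn^{-j/5}(1+\|G\|)^j(1+\|T\|)^{2j}$. Lemma~\ref{lem:crit} completes the proof.\qed

\section{Invariant subspaces: Proof of Proposition~\ref{pro:good}}\label{sec:good}

We write $X$ for $X_t$. In this section an event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $\exp(-n^{c'})$ for some $c'=c'(p)>0$. We use the Hanson--Wright inequality \cite{RuV13}. For $A\ge0$ and a vector $y$ of independent copies of $x_{11}$, it states that
\begin{equation}\label{HW}
\Prob\big(|y^*Ay-\Tr A|>u\big)\le2\exp\Big(-\frac{c'}{\|A\|}\min\Big(\frac{u^2}{\Tr A},u\Big)\Big).
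\end{equation}

\subsection{Delocalisation}
Put $\beta:=\epsilon/(10p)$, $m_0:=\lceil n^\beta\rceil$ and $\eta:=n^{-10p}$. Fix a deterministic $p'\times p'$ matrix $T$ with $p'\le p$ and $\|T\|\le C_0$. Consider the operator $\cX W:=XW-WT$ on $\C^{n\times p'}$. For a set $B$ of at most $m_0$ rows, let $P_B$ set these rows to zero, and define
\[
Q_B(W)^2:=\|W\|_2^2+\eta^{-2}\|P_B\cX W\|_2^2 .
\]

\begin{lemma}\label{lem:rows}
For fixed $T$ and $B$, w.o.p.\ $\|(XW)_B\|_2\lesssim m_0n^{-1/2}Q_B(W)$ for all $W$.
\end{lemma}

\begin{proof}
Let $z$ be an eigenvalue of $T$, and delete $m_0$ rows of $X-z$. For each remaining row $a$, there is a space of dimension $m_0$, independent of this row, that is orthogonal to the other remaining rows and to the $a$-th coordinate vector. By \eqref{HW}, w.o.p.\ every remaining row has distance at least $n^{-1/2}$ from the span of the others. The rectangular matrix then has all singular values at least $1/n$. So $X-z$ has at most $m_0$ singular values below $1/n$.

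In a Schur basis of $T$ the operator $\cX$ is block triangular, with diagonal blocks $X-z$. After a perturbation of rank at most $pm_0$ its inverse has norm $\cO(n^p)$. Hence $\Sigma:=(1+\eta^{-2}\cX^*P_B\cX)^{-1}$ has trace $\cO(m_0)$ w.o.p. The partial trace $\Sigma'$ of $\Sigma$ over $\C^{p'}$ has norm at most $p$, and it is independent of the rows of $X$ in $B$. For $a\in B$ we have $\|X_aW\|^2\le Q_B(W)^2X_a\Sigma'X_a^*$. By \eqref{HW}, the last factor is $\cO(m_0/n)$ w.o.p.
\end{proof}

For an invariant pair this bounds $W_BT$, which suffices away from the origin. Near the origin we use the next lemma.

\begin{lemma}\label{lem:origin}
There is $m\in[1,m_0]$ such that, for fixed $T$ with $\|T\|\le n^{-\beta}$ and fixed $B$ with $|B|=m$, w.o.p.\ $\|W_B\|_2\lesssim m_0n^{-1/2}Q_B(W)$ for all $W$.
\end{lemma}

\begin{proof}
Let $\mathsf D(m,\lambda)$ be the statement that for each $B$ of size $m$, w.o.p.\ $\lambda\|W_B\|_2\le Q_B(W)$ for all $W$. Clearly $\mathsf D(m_0,1)$ holds. We show that for $\lambda\ge1$ and $n^{c'}\le m\le m_0$,
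\begin{equation}\label{boot}
\mathsf D(m,\lambda)\ \Longrightarrow\ \mathsf D(m',c'\lambda_1),\qquad m':=\lfloor\sqrt m\rfloor,\quad\lambda_1:=\min\big(\lambda n^\beta,\sqrt n/m_0\big).
\end{equation}
A bounded number of iterations then proves the lemma.

Let $A_0:=(\cX\cX^*+\eta^2)^{-1}$, so that
\begin{equation}\label{var}
\br{V,A_0V}=\min_W\big(\|W\|_2^2+\eta^{-2}\|\cX W-V\|_2^2\big).
\end{equation}
Let $V$ be supported on a set $B$ of $m$ rows, and let $W$ be the minimiser. Then $Q_B(W)^2\le\br{V,A_0V}$. By Lemma~\ref{lem:rows} and $\mathsf D(m,\lambda)$,
\begin{equation}\label{block}
\|V\|_2\le\|(XW)_B\|_2+\|W_BT\|_2+\|\cX W-V\|_2\lesssim\lambda_1^{-1}\br{V,A_0V}^{1/2}.
\end{equation}
W.o.p.\ this holds simultaneously for $\lfloor n/m\rfloor$ disjoint sets $B$.

Now fix $B'$ of size $m'$, and let $Y$ be the $n\times m'$ matrix of the columns of $X$ in $B'$. Let $\cX_1$ be $P_{B'}\cX$ with these columns of $X$ replaced by zero. Put $A:=P_{B'}(\cX_1\cX_1^*+\eta^2)^{-1}P_{B'}$. Then $A$ is independent of $Y$, and $A-A_0$ has rank $\cO(m')$. If $W_{B'}=Z$, then $\cX_1W=P_{B'}\cX W-P_{B'}YZ$. So \eqref{var} for $\cX_1$, tested with $-W$, gives
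\[
\br{YZ,A\,YZ}\le Q_{B'}(W)^2 .
\]

Fix $Z$ with $\|Z\|_2=1$. Regard the left side as a quadratic form in $Y$, with eigenvalues $\mu_1\ge\mu_2\ge\cdots$. Choose a unit vector $\zeta$ with $\|\zeta^*Z\|\ge p^{-1/2}$. For the different sets $B$ above, the matrices $y\zeta^*$ with $y$ supported in $B$ form orthogonal subspaces of dimension $m$. By \eqref{block}, each of them contains a subspace of codimension $\cO(m')$ on which the form is at least $c'\lambda_1^2$. Removing the largest $\lfloor m/4\rfloor$ eigenvalues is a perturbation of rank at most $m/4$. Hence
\[
\sum_{i>m/4}\mu_i\ge H:=c'n\lambda_1^2 .
\]
This property depends on $A$ only, and it holds w.o.p.\ for all $Z$.

Condition on $A$, and replace each $\mu_i$ by $\min(\mu_i,H/m)$. The new form is smaller, its trace is at least $H/5$, and its norm is at most $H/m$. By \eqref{HW}, $\br{YZ,A\,YZ}\ge H/(10n)$ with probability at least $1-2e^{-c'm}$. Take a union bound over an $\eta^2$-net of matrices $Z$, which has $n^{\cO(m')}$ elements. Since $\|A\|\le\eta^{-2}$ and $\|Y\|\le C_0$, this proves \eqref{boot}.
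\end{proof}

We apply both lemmas on $\eta$-nets of matrices $T$ and to a family of sets $B$ covering all rows. If $XW=WT$, and $Q_B$ is defined with a net point within $\eta$ of $T$, then $Q_B(W)\le2\|W\|_2$. So w.o.p.\ all solutions of $XW=WT$ with $\|T\|\le C_0$ satisfy
\begin{equation}\label{two}
\|W_bT\|\lesssim\frac{m_0}{\sqrt n}\|W\|_2,\qquad\text{and}\qquad\|W_b\|\lesssim\frac{m_0}{\sqrt n}\|W\|_2\quad\text{if }\|T\|\le n^{-\beta}.
\end{equation}

Let $(W,T)$ be an invariant pair. Choose a circle around the origin, of radius in $[\frac12n^{-2\beta},n^{-2\beta}]$, at distance at least $c'n^{-2\beta}$ from the spectrum of $T$. The Riesz projections onto the inner and outer parts of the spectrum have norm $\cO(n^{2p\beta})$. Up to this factor we may treat the two invariant subspaces separately.

On the outer one $\|T^{-1}\|\lesssim n^{2p\beta}$, and we use the first bound in \eqref{two}. On the inner one we take $T$ upper triangular and put $D:=\operatorname{diag}(n^{-2\beta i})_i$. Then $\|D^{-1}TD\|\le n^{-\beta}$, and the second bound applies to $WD$. Altogether $\|W_b\|\lesssim n^{(4p+1)\beta-1/2}$, which is less than $n^{-1/2+\epsilon}$.

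\subsection{Absence of resonances}
Let $W$ be a delocalised isometry, that is, $\max_b\|W_b\|\le n^{-1/2+\epsilon}$. If $\theta\in\ran W$ and $|\theta|\le n^{1/3}$, then all $\theta_b$ are small, so $\psi(\theta)\gtrsim|\theta|^2$ by Taylor expansion. Call $\theta$ \emph{resonant} if $|\theta|\ge n^{1/3}$ and $\psi(\theta)\le n^{1/4}$. For $D\in[n^{1/3},\exp(n^{1/5})]$ let $\mathcal P_D$ be the set of pairs $(W,T)$ with $W$ a delocalised isometry and $\|T\|\le C_0$, such that a shortest resonant vector in $\ran W$ has length in $[D,2D]$ and is a positive multiple of the first column. To prove \eqref{nores}, it suffices to exclude invariant pairs in $\mathcal P_D$ for dyadic $D$. Put $\upsilon:=n^{1/8}/D$.

We first construct a net. If $d$ is the difference of two independent copies of $x'_{11}$, then $\psi(\theta)\gtrsim\E\operatorname{dist}(\Re(d\theta),2\pi\mathbf Z^n)^2$. Since $\E d^2=0$, the Paley--Zygmund inequality shows that two independent samples satisfy $|d_1|,|d_2|\le C$ and $|\Im d_1\bar d_2|\ge c'$ with probability at least $c'$. By Markov's inequality, for each resonant $\theta$ there are such $d_1,d_2$ for which $(\Re d_1\theta,\Re d_2\theta)$ lies within $Cn^{1/8}$ of $2\pi\mathbf Z^{2n}$.

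For $|\theta|\le2D$ we may round $d_1,d_2$ to a grid of mesh $1/D$. The map $\theta\mapsto(\Re d_1\theta,\Re d_2\theta)$ is bi-Lipschitz, and a ball of radius $CD$ contains at most $C^n(1+D/\sqrt n)^{2n}$ lattice points. This gives a $C\upsilon$-net for the first column. We use volumetric nets for $T$ and the other columns. Thus $\mathcal P_D$ contains a $C\upsilon$-net of cardinality at most
\begin{equation}\label{net}
D^CC^n(1+D/\sqrt n)^{2n}\upsilon^{-2n(p-1)} .
\end{equation}

Let $(W,T)\in\mathcal P_D$ and $u\in\C^p$. By Fourier inversion, a row $x_a$ of $x$ satisfies
\[
\E e^{-|x_aW-u|^2/\upsilon^2}\lesssim\upsilon^{2p}\int_{\C^p}e^{-\psi(W\zeta)/2-\upsilon^2|\zeta|^2/4}\dif\zeta\lesssim\upsilon^{2p}.
\]
Indeed, the region $|\zeta|\le n^{1/3}$ contributes $\cO(1)$ to the integral. For $n^{1/3}<|\zeta|<D$ we have $\psi>n^{1/4}$ by minimality, and for $|\zeta|\ge D$ we have $\upsilon^2|\zeta|^2\ge n^{1/4}$. These two regions contribute at most $CD^{2p}e^{-n^{1/4}/8}\le1$.

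By independence of the rows and Markov's inequality, $\Prob(\|XW-WT\|_2\le C\upsilon)\le(C\upsilon^{2p})^n$. If $\|X\|\le C_0$ and $X$ has an invariant pair in $\mathcal P_D$, then this event occurs for a point of the net. By \eqref{net} its probability is at most $D^C\big(C\upsilon(1+D/\sqrt n)\big)^{2n}\le e^{-n}$. Summing over dyadic $D$ completes the proof.\qed

\appendix

\section{Removal of the Gaussian component}\label{app:remove}

Let $\chi$ be fixed, let $\delta:=e^{-\ell}$, and put $X^\delta:=\sqrt{1-\delta^2}X+\delta G$. The polynomials $\cH_J$ of $X$ and $X^\delta$ differ by at most $\delta n^{CJ}$ in $L^2$. It remains to compare the correlation functions of the two matrices.

By \cite[Theorem 1.3]{Jain}, for deterministic $M$ with $\|M\|\le2^{n^{0.001}}$ and for $2^{-n^{0.001}}\le\alpha<1$,
\[
\Prob\Big(s_{\min}(M+\sqrt nX)\le\big(C(\|M\|+\sqrt n)\alpha^{-1}n^2\big)^{-300\log(1/\alpha)/\log n}\Big)\le C\alpha,
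\]
where $C$ depends only on $\chi$. Take $\alpha=\exp(-\ell^{1/3})$ and $M=-\sqrt nz$ with $|z|\le2C_0$. Outside an event of probability $C\alpha$ we get $s_{\min}(X-z)\ge\sqrt\delta$ and $\|X-X^\delta\|\lesssim\delta$. There $\log|\det(X-z)|$ and $\log|\det(X^\delta-z)|$ differ by $\cO(n\sqrt\delta)$. When the matrices have norm at most $C_0$, both functions have $L^2$ norm $\cO(n)$ on $|z|\le2C_0$. On that event their expected $L^1$ distance is therefore at most $n^C\sqrt\alpha$.

We cut off the test function outside this disk. By inclusion--exclusion, \eqref{corr} is a combination of unrestricted sums over $k\le p$ eigenvalues, and
\[
\sum_{i_1,\dots,i_k}g(\sigma_{i_1},\dots,\sigma_{i_k})=\frac1{(2\pi)^k}\int\Delta_1\cdots\Delta_kg\prod_{i=1}^k\log|\det(X-z_i)|\dif^2z_i .
\]
Hence the correlation functions of $X$ and $X^\delta$ differ by at most $n^C\sqrt\alpha\exp(n^c)\le n^{-J}$ in the norm $\|\cdot\|_*$.

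\section{Polynomial weights: Proof of Theorems~\ref{thm:decay} and~\ref{thm:rate}}\label{app:gin}

Write $\cH_J=\sum_{d<J}H_d$ with $H_0:=1$ and $H_d:=\cH_{d+1}-\cH_d$. Correspondingly, $\rho_p^{[J]}=\sum_{d<J}\rho_{p,d}$. The total variation bound for $X^\delta$ at the orders $d$ and $d+1$, with the comparison of the weights in Appendix~\ref{app:remove}, gives
\begin{equation}\label{rhod}
\|\rho_{p,d}\|_{L^1}\lesssim n^{p+1-d/500}.
\end{equation}
In the Schur decomposition of $G$, the unitary and the strictly triangular part are independent of the eigenvalues. Hence $\Upsilon_d:=\E[H_d(G)\mid\sigma]$ is a symmetric polynomial of degree at most $d$. So it is a polynomial in the power sums $\sum_i\sigma_i^a\bar\sigma_i^b$, with coefficients at most $n^{Cd}$.

\begin{lemma}\label{lem:bounded}
For fixed $d$, $\Upsilon_d$ is a polynomial with bounded coefficients in the centred power sums with $1\le a+b\le d$.
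\end{lemma}

\begin{proof}
Let $\Phi$ be invariant with $\E|\Phi(G)|^2=1$, and evaluate $\br\cdot_\Phi$ at $G$. This functional is exactly invariant under unitary conjugation of $\xi$. In particular it vanishes on graphs with a charged vertex. By the first fundamental theorem of invariant theory, any $\br\Gamma_\Phi$ with $|\Gamma|=d$ is a sum of at most $d!$ values on graphs with $d$ edges and $d$ vertices. Such a graph has at least $c'n^d$ distinct relabellings, and these correspond to orthogonal Hermite polynomials. Bessel's inequality gives $|\br\Gamma_\Phi|\lesssim n^{-d/2}$.

An uncharged graph in the part of degree $d$ of $e^{\Xi_0}$ has minimal degree at least $4$, so it has at most $d/2$ vertices. Hence $|\E\Phi H_d|\lesssim1$, and therefore $\|\Upsilon_d\|_{L^2}\lesssim1$. By \cite{RiV}, centred real polynomial linear statistics of $G$ converge jointly in moments to Gaussians, and the limiting variance for $g$ is at least $\frac1{4\pi}\int_{|z|<1}|\nabla g|^2$. So the Gram matrix of the monomials in the centred power sums has an invertible limit. The lemma follows.
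\end{proof}

We generate polynomial weights by the formal tilt $\prod_ie^{g(\sigma_i)}$. Here $g(z,\bar w):=\sum s_{ab}z^a\bar w^b$ with formal variables $s_{ab}$, and $g(z):=g(z,\bar z)$. Let $\Pi_n$ be the projection onto the orthonormal functions $e_k(z)\propto z^ke^{-n|z|^2/2}$, $0\le k<n$. Then $\Pi_\infty=\mathsf K_{n/\pi}$. The tilted ensemble is determinantal, with correlation functions
\[
\rho_p^g=\det\big[e^{g(z_i)}\Pi^g(z_i,z_j)\big]_{i,j=1}^p,\qquad\Pi^g:=\sum_{k\ge0}\Pi_n\big((1-e^g)\Pi_n\big)^k .
\]
Differentiating in the $s_{ab}$ at zero gives $\rho_p^{[J]}=\Lambda_J[\rho_p^g]$. Here $\Lambda_J$ is a linear combination of Taylor coefficients in the $s_{ab}$. It does not depend on $p$, and $\Lambda_J[1]=1$. For fixed $J$ its coefficients are bounded, by Lemma~\ref{lem:bounded} and the moment convergence used in its proof. Estimates involving $g$ are understood coefficientwise.

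Multiplication by a monomial of degree $d$, compressed to the span of the $e_k$, is a band matrix of width $d$. So replacing $\Pi_n$ by $\Pi_\infty$ in $\rho_{p,d}$ only affects indices $k\ge n-d$. On $\DD_\tau$ this causes an error $\cO(e^{-c'n})$, uniformly in $d\le n^c$.

Gaussian integration gives two rules. The operator $\Pi_\infty h\Pi_\infty$ has kernel $(e^{\partial\bar\partial/n}h)(z,\bar w)\Pi_\infty(z,w)$. Kernels $u(z,\bar w)\Pi_\infty$ and $v(z,\bar w)\Pi_\infty$ compose to $\sum_k(k!\,n^k)^{-1}\bar\partial^ku\,\partial^kv$ times $\Pi_\infty$. Since $\Pi^g$ inverts the compression of $e^g$, on $\DD_\tau$ we obtain
\begin{equation}\label{symbol}
\Pi^g(z,w)=e^{-g(z,\bar w)}\Big(1-\frac{\partial\bar\partial g(z,\bar w)}n+\cO(n^{-2})\Big)\Pi_\infty(z,w)+\cO(e^{-c'n}).
\end{equation}
In the prefactor of $\Pi_\infty$, the coefficient of $\prod_is_{a_ib_i}$ is a polynomial in $z,\bar w$ of degree at most $\sum_i(a_i+b_i)$.

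To identify two constants we use \cite[Theorem 2.2]{CESclt}. For real smooth $f_1,f_2$ with compact support in the open unit disk, it gives
\begin{equation}\label{CES}
\begin{split}
\int f_1\dif\rho_1&=\frac1\pi\int f_1(z)\big(n-\kappa_4(2|z|^2-1)\big)\dif^2z+o(1),\\
\operatorname{Cov}\Big(\sum_if_1(\sigma_i),\sum_if_2(\sigma_i)\Big)&=\frac1{4\pi}\int\nabla f_1\cdot\nabla f_2+\frac{\kappa_4}{\pi^2}\int f_1\int f_2+o(1).
\end{split}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
Take $J=\lfloor n^c\rfloor$. By Theorem~\ref{thm:main} and \eqref{rhod}, we may replace $\rho_1,\rho_2$ by $\rho_1^{[J]},\rho_2^{[J]}$. By \eqref{symbol}, up to $\cO(e^{-c'n})$,
\[
\rho_{1,d}=P_d,\qquad\rho_{2,d}=A_d+B_de^{-n|z-w|^2},
\]
with polynomials of degree at most $d$. The coefficients of such a polynomial are bounded by $C^d$ times its $L^1$ norm on a fixed ball. Applying \eqref{rhod} on a ball away from the diagonal shows that the coefficients of $P_d$ and $A_d$ are at most $C^dn^{3-d/500}$. Applying it again in the variables $z$ and $\zeta:=\sqrt n(w-z)$ then gives
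\[
|B_d|\le C^dn^{4-d/500}(1+|\zeta|)^d .
\]
Put $d_0:=10^4$. The terms with $d\ge d_0$ contribute $o(1)$ to $a_n$ in every $C^k$ norm, and $\cO(n^{-1})$ to $b_n$ for $|\zeta|\le n^c$. For $|\zeta|>n^c$ their Gaussian part is at most $\exp(-n^{2c}/2)$, and we include it in $\nu_n$.

For the remaining terms put $\Lambda:=\Lambda_{d_0}$. By \eqref{symbol}, the coefficient of $e^{-n|z-w|^2}$ is
\[
-\frac{n^2}{\pi^2}\Lambda\Big[e^{g(z,\bar z)+g(w,\bar w)-g(z,\bar w)-g(w,\bar z)}\big(1+\cO(n^{-1})\big)\Big].
\]
The exponent is $\cO(|z-w|^2)$ and $\Lambda[1]=1$, which gives the bound on $b_n$.

The polynomial part is $\Lambda[\rho_1^g(z)\rho_1^g(w)]-\Lambda[\rho_1^g(z)]\Lambda[\rho_1^g(w)]$. Since $\rho_1^g=n/\pi+\cO(1)$, it has bounded degree and bounded coefficients. By \eqref{CES}, applied to test functions with disjoint supports, all its limit points equal the constant $\kappa_4/\pi^2$.
\end{proof}

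\begin{proof}[Proof of Theorem~\ref{thm:rate}]
Take $J=500(p+4)$, so that the error in \eqref{main} is $n^{-3}$, and put $\Lambda:=\Lambda_J$. Throughout, $y_i:=z_i-z_0=\cO(n^{-1/2})$.

(i) Replacing $g$ by $g-g(z_0)$ does not change $\rho_p^g$. Then $e^{g(z_i)}=1+\cO(n^{-1/2})$. Each coefficient of $\Pi^g-\Pi_n$ is a sum of products $\Pi_nh_1\Pi_n\cdots h_k\Pi_n$, with polynomials $h_i$ vanishing at $z_0$. For $\pi_w:=\Pi_\infty(\cdot,w)$ and $|w-z_0|\lesssim n^{-1/2}$ write
\[
\Pi_nh_k\Pi_n\pi_w=\Pi_nh_k\pi_w-\Pi_nh_k(\Pi_\infty-\Pi_n)\pi_w .
\]
The first vector has norm $\cO(1)$. The second is a combination of the $e_i$ with $i=n-\cO(1)$. Its coefficients are $\cO(n^{1/4})$, because $\|e_i\|_\infty\lesssim n^{1/4}$ for $i=n+\cO(1)$. The remaining factors are bounded band matrices, so they preserve this decomposition. Unit vectors in the range of $\Pi_n$ are bounded by $\sqrt n$ pointwise. Thus $\Pi^g(z_i,z_j)=\Pi_n(z_i,z_j)+\cO(\sqrt n)$. Hence $\Lambda[\rho_p^g]=\rho_p^{[1]}+\cO(n^{p-1/2})$, and the support of $f_{z_0}$ has volume $\cO(n^{-p})$.

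(ii) Put $\vartheta:=\partial\bar\partial g(z_0)$. For a permutation $\varsigma$, the purely holomorphic and purely antiholomorphic terms cancel in
\[
\sum_i\big(g(z_i,\bar z_i)-g(z_i,\bar z_{\varsigma(i)})\big)=\vartheta\sum_i\big(|y_i|^2-y_i\bar y_{\varsigma(i)}\big)+\cO(n^{-3/2}).
\]
By \eqref{symbol}, applied on $\DD_{\tau/2}$, the term of $\varsigma$ in $\rho_p^g$ is
\[
\operatorname{sgn}(\varsigma)\Big(\frac{n-\vartheta}\pi\Big)^p\exp\Big(-(n-\vartheta)\sum_i\big(|y_i|^2-y_i\bar y_{\varsigma(i)}\big)\Big)+\cO(n^{p-3/2}).
\]
The main term is affine in $\vartheta$ up to $\cO(n^{p-2})$. Applying $\Lambda$ therefore replaces $\vartheta$ by $\Lambda[\vartheta]$. This proves the claim with $\varrho_n(z_0):=(n-\Lambda[\vartheta])/\pi$. Finally, $\Lambda[\partial\bar\partial g]$ is a polynomial of bounded degree with bounded coefficients, and $\rho_1^{[J]}=\varrho_n+\cO(n^{-1})$ on $\DD_\tau$. The first line of \eqref{CES} identifies the limit of this polynomial as $\kappa_4(2|z|^2-1)$.
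\end{proof}

\begin{thebibliography}{99}
\bibitem{CEK1} G. Cipolloni, L. Erd\H{o}s, O. Kolupaiev, \emph{The eigenvalues of i.i.d.\ matrices are hyperuniform}, arXiv:2602.17628.
\bibitem{CEK2} G. Cipolloni, L. Erd\H{o}s, O. Kolupaiev, \emph{Perimeter law for eigenvalues of complex i.i.d.\ matrices}, arXiv:2612.33225.
\bibitem{CESedge} G. Cipolloni, L. Erd\H{o}s, D. Schr\"oder, \emph{Edge universality for non-Hermitian random matrices}, Probab. Theory Related Fields \textbf{179} (2021).
\bibitem{CESclt} G. Cipolloni, L. Erd\H{o}s, D. Schr\"oder, \emph{Central limit theorem for linear eigenvalue statistics of non-Hermitian random matrices}, Comm. Pure Appl. Math. \textbf{76} (2023), arXiv:1912.04100.
\bibitem{CESmeso} G. Cipolloni, L. Erd\H{o}s, D. Schr\"oder, \emph{Mesoscopic central limit theorem for non-Hermitian random matrices}, Probab. Theory Related Fields \textbf{188} (2024).
\bibitem{EKS} A. Edelman, E. Kostlan, M. Shub, \emph{How many eigenvalues of a random matrix are real?}, J. Amer. Math. Soc. \textbf{7} (1994).
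\bibitem{Gin} J. Ginibre, \emph{Statistical ensembles of complex, quaternion, and real matrices}, J. Math. Phys. \textbf{6} (1965).
\bibitem{HC} Harish-Chandra, \emph{Invariant differential operators and distributions on a semisimple Lie algebra}, Amer. J. Math. \textbf{86} (1964).
\bibitem{Jain} V. Jain, \emph{Quantitative invertibility of random matrices: a combinatorial perspective}, Discrete Anal. 2021:10, arXiv:1908.11255.
\bibitem{KKP} A. Khorunzhy, B. Khoruzhenko, L. Pastur, \emph{Asymptotic properties of large random matrices with independent entries}, J. Math. Phys. \textbf{37} (1996).
\bibitem{KWB} D. Kunisky, A. Wein, A. Bandeira, \emph{Notes on computational hardness of hypothesis testing: predictions using the low-degree likelihood ratio}, arXiv:1907.11636.
\bibitem{LO} K. Luh, S. O'Rourke, \emph{Eigenvectors and controllability of non-Hermitian random matrices and directed graphs}, arXiv:2004.10543.
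\bibitem{MO} A. Maltsev, M. Osman, \emph{Bulk universality for complex non-Hermitian matrices with independent and identically distributed entries}, Probab. Theory Related Fields \textbf{193} (2025).
\bibitem{RiV} B. Rider, B. Vir\'ag, \emph{The noise in the circular law and the Gaussian free field}, Int. Math. Res. Not. (2007).
\bibitem{RuV08} M. Rudelson, R. Vershynin, \emph{The Littlewood--Offord problem and invertibility of random matrices}, Adv. Math. \textbf{218} (2008).
\bibitem{RuV13} M. Rudelson, R. Vershynin, \emph{Hanson--Wright inequality and sub-Gaussian concentration}, Electron. Commun. Probab. \textbf{18} (2013).
\bibitem{RuV15} M. Rudelson, R. Vershynin, \emph{Delocalization of eigenvectors of random matrices with independent entries}, Duke Math. J. \textbf{164} (2015).
\bibitem{TV} T. Tao, V. Vu, \emph{Random matrices: universality of local spectral statistics of non-Hermitian matrices}, Ann. Probab. \textbf{43} (2015).
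\end{thebibliography}

\end{document}
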